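\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title[Twists of fixed order]{On the non-vanishing of twists of fixed order\\ of $L$-functions of elliptic curves}
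\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that, for every elliptic curve $E$ over $\Q$ and every $d>1$, there are infinitely many Dirichlet characters $\chi$ of order $d$ with $L(E,\chi,1)\neq0$. We prove this for every semistable $E$ when $d$ has an odd prime factor of good reduction, and for every $E$ when $d$ has a prime factor $p\geq5$ of good ordinary reduction. Nothing is assumed about the rank, the Tamagawa numbers or the image of Galois. For semistable curves and characters of prime-power order we obtain a positive density of prime conductors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Discussion of the results}
Let $E$ be an elliptic curve over $\Q$ and $d>2$ an integer. The conjectures of David, Fearnley and Kisilevsky \cite{DFK} lead one to expect that $L(E,\chi,1)\neq0$ for almost all Dirichlet characters $\chi$ of order $d$. However, the first moment of this family is beyond current analytic methods, and it is an open problem to show that even infinitely many of the values are non-zero.

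The known results for odd $d$ rest on congruences modulo a prime factor $p$ of $d$. Fearnley, Kisilevsky and Kuwata \cite{FKK} treated $d=p$ when the algebraic part of $L(E,1)$ is a $p$-adic unit. Kriz and Nordentoft \cite{KN} treated the case that $L(E,1)\neq0$ and $E[p]$ is irreducible, and also the case that Kurihara's conjecture holds modulo $p$. These conditions leave out, for example, curves of positive rank with a rational point of order $p$.

In this article we remove all conditions on the rank and on $E[p]$. Our main result, Theorem \ref{main}, shows that $L(E,\chi,1)\neq0$ for infinitely many $\chi$ of order $d$ whenever
\begin{itemize}
\item $E$ is semistable and has good reduction at some odd prime factor of $d$, or
\item $E$ is arbitrary and has good ordinary reduction at some prime factor $p\geq5$ of $d$.
\end{itemize}
In particular, it settles the problem for semistable curves and all odd orders prime to the conductor. We do not settle it for all pairs $(E,d)$, and Remark \ref{limits} describes what is left.

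The proof has two independent parts. In \S\ref{selmer} we construct twists of order $p^m$ with finite Selmer group. Mazur and Rubin \cite{MR} do this, when the image of Galois is large, by killing the Selmer group modulo $\pi=\zeta_{p^m}-1$. That is not possible in general, and so we instead prevent classes modulo $\pi$ from lifting modulo $\pi^2$. For curves with a point of order $p$ we make a descent on a lattice that is not the Tate module of any isogenous curve.

In \S\ref{zeta} we pass from Selmer groups to $L$-values. We show that Kato's zeta element over an abelian $p$-extension belongs to the determinant of Iwasawa cohomology, without assuming that the image of Galois is large or that a $\mu$-invariant vanishes. The main conjecture for $E$ itself then yields a converse theorem for all twists of $p$-power order. The two parts are combined with known cases of the main conjecture in \S\ref{nonvanishing}.

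\subsection{General notation}
Throughout, $E$ has conductor $N$ and $p$ is an odd prime. We set $T:=T_p(E)$, $V:=T\otimes\Q_p$ and $W:=E[p]$. We write $\rho$ for the action of $G_\Q$ on $T$, $\omega$ for the mod $p$ cyclotomic character and $\langle-,-\rangle\colon W\times W\to\mu_p$ for the Weil pairing. For a prime $v$, the symbols $G_v$, $I_v$ and $\Fr_v$ denote a decomposition group, its inertia subgroup and an arithmetic Frobenius element.

We fix embeddings of $\overline\Q$ into $\mathbb{C}$ and $\overline\Q_p$, and regard Dirichlet characters as characters of $G_\Q$ via $\chi(\Fr_v)=\chi(v)$. The twist of $V$ by $\chi$ is $V_\chi$, and $H^1_f(\Q,V_\chi)$ is its Bloch--Kato Selmer group. Since $E$ has finite torsion over every non-archimedean local field, $H^0(\Q_v,V_\chi)$ and $H^2(\Q_v,V_\chi)$ vanish for all $v$, and $H^1(\Q_v,V_\chi)$ vanishes for $v\neq p$. For a lattice in $V_\chi$, the local group $H^1_f$ is the full preimage of $H^1_f(\Q_v,V_\chi)$.

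Cochains are continuous and inhomogeneous, with differential $\partial$. We write $\inv_v$ for the isomorphism $H^2(\Q_v,\mu_p)\simeq\F_p$.

\section{Selmer groups of twists}\label{selmer}

\subsection{Notation and hypotheses}
We fix $m\geq1$ and a primitive $p^m$-th root of unity $\zeta$, and set $\cO:=\Z_p[\zeta]$ and $\pi:=\zeta-1$. Note that $p\in\pi^2\cO$. For a character $\chi\colon G_\Q\to\langle\zeta\rangle$ we set $T_\chi:=T\otimes\cO(\chi)$ and define $\xi_\chi\in\Hom(G_\Q,\F_p)$ by
\[ \chi\equiv1+\pi\xi_\chi\pmod{\pi^2}.\]
Thus $T_\chi/\pi T_\chi=W$, and $T_\chi/\pi^2T_\chi=W\oplus\pi W$ as a vector space.

\begin{hypothesis}\label{hyp}
The curve $E$ has good or multiplicative reduction at $p$. If $p=3$ and $W$ has a trivial composition factor, then $E$ is semistable.
\end{hypothesis}

Suppose that the hypothesis holds and $W$ is reducible. Then the reduction at $p$ is ordinary or multiplicative, and so one composition factor of $W$ is unramified at $p$.

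Borrowing a term from \cite{MR}, we call an element $\sigma$ of $G_{\Q(\mu_p)}$ `silent' if $\sigma-1$ is invertible on $W$. A prime $q\nmid Np$ is silent if $\Fr_q$ is. In that case $H^i(\Q_q,W)=0$ for all $i$.

\subsection{Statement of the main result}

\begin{theorem}\label{algebraic}
Assume Hypothesis \ref{hyp} and fix a positive integer $M$. Then there are a square-free integer $n_0$ prime to $MNp$ and a set of primes of positive density with the following property: for each $q$ in this set there is a character $\chi$ of order $p^m$ and conductor $n_0q$ such that $H^1_f(\Q,V_\chi)=0$.

If $W$ is irreducible, or has a trivial composition factor, then one can take $n_0=1$.
\end{theorem}

\begin{remark}
For large image, results of this kind are due to Mazur and Rubin \cite{MR}, whose method we use in Proposition \ref{lines}. The pairing in \S\ref{first case} is a form of the height pairing of Mazur and Tate \cite{MT}. Its control by Frobenius elements is analogous to Smith's governing fields for $4$-Selmer groups \cite{Smith}.
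\end{remark}

The theorem depends only on the isogeny class of $E$. We prove it in \S\ref{first case} and \S\ref{second case}.

\subsection{Preliminary observations}

\begin{lemma}\label{tame}
Let $q\nmid Np$ be a prime with $\chi(I_q)=\langle\zeta\rangle$. Choose $\iota\in I_q$ with $\chi(\iota)=\zeta$ and a Frobenius element $\phi\in G_q$ with $\chi(\phi)=1$. Then every cocycle $x\colon G_q\to V_\chi$ satisfies
$(\rho(\phi)-1)x(\iota)=\pi x(\phi)$.
\end{lemma}

\begin{proof}
One has $x=\partial w$ for some $w$, so that $x(\iota)=\pi w$ and $x(\phi)=(\rho(\phi)-1)w$.
\end{proof}

\begin{lemma}\label{commutator}
Let $c$ and $c'$ be cocycles of $G_\Q$ with values in two modules that are equivariantly paired into a third, and suppose that $\partial h=c\cup c'$. Let $H$ be a subgroup acting trivially on all three modules. Then for $g,g'\in H$ one has
\[ h([g,g'])=\langle c(g'),c'(g)\rangle-\langle c(g),c'(g')\rangle.\]
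If $\gamma$ is a product of commutators of $H$ and $\sigma\in G_\Q$, then $c(\gamma\sigma)=c(\sigma)$, $c'(\gamma\sigma)=c'(\sigma)$ and $h(\gamma\sigma)=h(\gamma)+h(\sigma)$.
\end{lemma}

\begin{proof}
The restrictions of $c$ and $c'$ to $H$ are homomorphisms, so they vanish at $\gamma$. The last assertion then follows from the identity
\[ h(gg')=h(g)+gh(g')-\langle c(g),gc'(g')\rangle.\]
In particular $h([g,g'])=h(gg')-h(g'g)$, and the same identity gives the stated value.
\end{proof}

For a finite set of primes $\Sigma$ we set $K_\Sigma:=\Q(W,\mu_{p^m},\{v^{1/p^m}\}_{v\in\Sigma})$.

\begin{lemma}\label{image}
Assume Hypothesis \ref{hyp} and that $W$ has no trivial composition factor.
\begin{itemize}
\item[(i)] There is a silent element $\sigma_0$ that fixes all $p$-power roots of all rational numbers.
\item[(ii)] For every composition factor $B$ of $W$ and every $\Sigma$, the restriction map $H^1(\Q,B)\to\Hom(G_{K_\Sigma},B)$ is injective.
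\end{itemize}
\end{lemma}

\begin{proof}
If $G_{\Q(\mu_p)}$ acted on $W$ through a $p$-group, then the composition factors would be powers of $\omega$, and the one unramified at $p$ would be trivial. So some $\sigma_0\in G_{\Q(\mu_p)}$ acts non-trivially on $W$ and generates a procyclic group of order prime to $p$. A non-trivial semisimple element of $\mathrm{SL}_2(\F_p)$ has no fixed vector, and the roots in claim (i) generate a pro-$p$ extension of $\Q(\mu_p)$. This proves (i).

For (ii) we must show that $H^1(\Gal(K_\Sigma/\Q),B)=0$. The $p$-group $\Gal(K_\Sigma/\Q(W))$ has a normal series on whose quotients $G_\Q$ acts via $1$ or $\omega$. If $W$ is irreducible, it therefore suffices to note that $\Gal(\Q(W)/\Q)$ either has order prime to $p$ or contains $-1$.

Otherwise the composition factors are characters $\varphi$ and $\psi=\omega\varphi^{-1}$, with $\varphi\neq1$ unramified at $p$. The group $\Gal(K_\Sigma/\Q)$ then has a normal Sylow $p$-subgroup, whose chief factors afford characters in the set $\{1,\omega,\psi/\varphi,\varphi/\psi\}$. It is enough to show that neither $\varphi$ nor $\psi$ is in this set. For $\varphi$ this holds because the last three characters are ramified at $p$. The character $\psi$ is non-trivial, and each of $\psi=\omega$ and $\psi=\psi/\varphi$ forces $\varphi=1$. Finally, $\psi^2=\varphi$ forces $p=3$ by restriction to $I_p$, and then $\varphi=\psi^2=1$.
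\end{proof}

\subsection{The case of no trivial composition factor}\label{first case}
In this subsection we make the assumptions of Lemma \ref{image}.

\subsubsection{A preliminary twist}
Call a character $\chi_0$ `admissible' if it is trivial on $G_v$ for all $v\mid Np$ and is a product, possibly empty, of characters of order $p^m$ whose conductors are distinct primes $q\nmid MNp$ that split completely in $\Q(W,\mu_{p^m})$. Write $n_0$ for its conductor and $\xi_0$ for $\xi_{\chi_0}$.

Let $L_v$ be the image of $H^1_f(\Q_v,T_{\chi_0})$ in $H^1(\Q_v,W)$. If $v\mid Np$, this is the Kummer image of $E(\Q_v)$, and if $v\nmid Npn_0$ it is the unramified subgroup. For $q\mid n_0$ one has
\[ L_q=\xi_0\cdot W\subset\Hom(G_q,W).\]
Indeed, Lemma \ref{tame} gives one inclusion, and for $t\in T$ the cocycle $\partial(t/\pi)$ is integral and reduces to $\xi_0\cdot t$. In all cases $L_v$ is its own orthogonal complement.

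Let $S(\chi_0)\subset H^1(\Q,W)$ be the Selmer group for these local conditions. For a $G_\Q$-stable line $A\subset W$, we define $S_A(\chi_0)\subset H^1(\Q,A)$ and $S_{W/A}(\chi_0)\subset H^1(\Q,W/A)$ by taking the preimages and the images of the $L_v$. These two Selmer structures are dual to each other.

\begin{proposition}\label{lines}
After replacing $E$ by an isogenous curve, there is an admissible $\chi_0$ such that $S_A(\chi_0)=0$ for every stable line $A$.
\end{proposition}

\begin{proof}
If $W$ is irreducible, take $\chi_0=1$. Otherwise set
\[\delta(E,A):=\dim S_A(\chi_0)-\dim S_{W/A}(\chi_0).\]
By the Greenberg--Wiles formula this is independent of $\chi_0$, since each $q\mid n_0$ contributes $\dim(\xi_0A)-\dim H^0(\Q_q,A)=0$. For $\chi_0=1$ the two groups are the Selmer groups of the isogeny $E\to E/A$ and of its dual. Hence $\delta$ changes sign when an isogeny is replaced by its dual. The stable lattices of $V$ up to homothety form a finite tree, so a path along edges with $\delta>0$ must end. We may therefore assume that $\delta(E,A)\leq0$ for all $A$.

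Choose $\chi_0$ to minimize $\sum_A\dim S_A(\chi_0)$, and suppose that $S_A(\chi_0)$ contains a non-zero class $a$. Then $S_{W/A}(\chi_0)$ contains a non-zero class $b$. Let $\Sigma$ be the set of primes dividing $MNpn_0$. A group is not the union of two proper subgroups, so Lemma \ref{image}(ii) and Chebotarev's theorem give a prime $q\notin\Sigma$ that splits completely in $K_\Sigma$ and at which both $a$ and $b$ are non-zero. Let $\chi_q$ have order $p^m$ and conductor $q$. Then $\chi_0\chi_q$ is admissible, and its local conditions agree with those of $\chi_0$ away from $q$.

By reciprocity, any class in $S_A(\chi_0\chi_q)$ is orthogonal to $b$ at $q$, and so is unramified at $q$. As $\xi_{\chi_0\chi_q}$ is ramified at $q$, the class vanishes there. Thus $S_A(\chi_0\chi_q)$ is a subgroup of $S_A(\chi_0)$ that does not contain $a$. If there is a second stable line $A'$, the same argument with $b$ replaced by the image of $a$ in $S_{W/A'}(\chi_0)$ shows that $S_{A'}(\chi_0\chi_q)\subseteq S_{A'}(\chi_0)$. This contradicts minimality.
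\end{proof}

\subsubsection{The obstruction modulo $\pi^2$}
Fix $E$ and $\chi_0$ as in Proposition \ref{lines}, and $\sigma_0$ as in Lemma \ref{image}(i). Choose cocycles $c_1,\dots,c_n$ that represent a basis of $S(\chi_0)$. Since $\sigma_0$ is silent, we can arrange that $c_i(\sigma_0)=0$.

Each class $c_i\cup c_j$ in $H^2(\Q,\mu_p)$ is locally trivial and hence zero, so there are cochains $h_{ij}$ with $\partial h_{ij}=c_i\cup c_j$. Let $\Sigma$ be a finite set of primes, containing those that divide $MNpn_0$, such that all $c_i$ and $h_{ij}$ factor through a finite Galois extension unramified outside $\Sigma$.

\begin{lemma}\label{diagonal}
Every diagonal matrix with entries in $\mu_p$ is equal to $(h_{ij}(\gamma))_{i,j}$ for some product $\gamma$ of commutators of $G_{K_\Sigma}$.
\end{lemma}

\begin{proof}
We claim that $(c_1,\dots,c_n)\colon G_{K_\Sigma}\to W^n$ is surjective. Its image is a $G_\Q$-submodule. If it is proper, then it is killed by a non-zero equivariant map $W^n\to B$, where $B=W/A$ is a simple quotient of $W$. Complex conjugation has distinct eigenvalues on $W$, so $\Hom_{G_\Q}(W,B)$ is one-dimensional. Hence the image in $H^1(\Q,B)$ of some non-zero element of $S(\chi_0)$ vanishes on $G_{K_\Sigma}$. By Lemma \ref{image}(ii) that image is zero. This is impossible, since either $A=0$ or $S_A(\chi_0)=0$.

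Given $k$ and $w,w'\in W$, we may thus choose $g,g'\in G_{K_\Sigma}$ with $c_i(g)=\delta_{ik}w$ and $c_i(g')=\delta_{ik}w'$. Lemma \ref{commutator} gives $h_{ij}([g,g'])=-2\delta_{ik}\delta_{jk}\langle w,w'\rangle$, and $h_{ij}$ is additive on products of commutators.
\end{proof}

For any character $\chi$, a cochain $c+\pi c^{(1)}$ with values in $T_\chi/\pi^2T_\chi$ is a cocycle if and only if
\begin{equation}\label{lift}
\partial c=0\quad\text{and}\quad\partial c^{(1)}=-\xi_\chi\cup c.
\end{equation}
For $v\in\Sigma$ choose a cocycle $x_{i,v}\colon G_v\to T_{\chi_0}$ that lifts $c_i$ and whose class lies in $H^1_f$. Write $x_{i,v}\equiv c_i+\pi c_{i,v}$ modulo $\pi^2$. By (\ref{lift}), $c_{i,v}\cup c_j-\xi_0\cup h_{ij}$ is a $2$-cocycle on $G_v$, and we set
\[ b_{ij}:=\sum_{v\in\Sigma}\inv_v(c_{i,v}\cup c_j-\xi_0\cup h_{ij}).\]

Fix an isomorphism $u\colon\mu_p\to\F_p$. Any square matrix over a field becomes invertible after adding a suitable diagonal matrix. By Lemmas \ref{commutator} and \ref{diagonal} we can therefore choose $\gamma$ so that, for $\sigma:=\gamma\sigma_0$,
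\begin{equation}\label{invertible}
\det\bigl(b_{ij}-u(h_{ij}(\sigma))\bigr)_{i,j}\neq0.
\end{equation}

Let $q\notin\Sigma$ be a prime such that $\Fr_q$ agrees with $\sigma$ on a fixed finite Galois extension that contains $K_\Sigma$ and through which the $c_i$ and $h_{ij}$ factor. Such primes have positive density. They are silent and congruent to $1$ modulo $p^m$. Let $\chi_q$ have order $p^m$ and conductor $q$, and set $\chi:=\chi_0\chi_q$. Each $v\in\Sigma$ is a $p^m$-th power modulo $q$, so $\chi=\chi_0$ on $G_v$.

Since $c_i(\sigma)=0$, the $c_i$ vanish on $G_q$, and $h_{ij}$ restricts to an unramified homomorphism $G_q\to\mu_p$. As $\xi_\chi$ is ramified at $q$, after replacing $\chi_q$ by a power prime to $p$ we have
\begin{equation}\label{at q}
\inv_q(\xi_\chi\cup h_{ij})=u(h_{ij}(\sigma))\quad\text{for all $i$ and $j$.}
\end{equation}

Suppose that $H^1_f(\Q,V_\chi)\neq0$. Represent a non-zero element by a cocycle $x$ with values in $T_\chi$ whose class is not divisible by $\pi$. Its reduction is a non-zero element of $S(\chi_0)$, because $H^1(\Q_q,W)=0$. After changing $x$ by a coboundary, we have $x\equiv c+\pi c^{(1)}$ modulo $\pi^2$, where $c=\sum_ia_ic_i$ and the $a_i\in\F_p$ are not all zero. For each $j$, (\ref{lift}) shows that
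\[ y_j:=c^{(1)}\cup c_j-\xi_\chi\cup\sum_ia_ih_{ij}\]
is a $2$-cocycle of $G_\Q$ with values in $\mu_p$. We compute its local invariants.

Outside $\Sigma\cup\{q\}$ all the cochains involved are unramified, so the invariant is zero. At $q$ it is $-\sum_ia_iu(h_{ij}(\sigma))$, by (\ref{at q}). For $v\in\Sigma$, lift the $a_i$ to integers. Then $x-\sum_ia_ix_{i,v}$ is $\pi$ times a cocycle whose class lies in $H^1_f(\Q_v,T_{\chi_0})$. So $c^{(1)}-\sum_ia_ic_{i,v}$ represents an element of $L_v$, and is orthogonal to $c_j$. The invariants at $\Sigma$ therefore add up to $\sum_ia_ib_{ij}$.

Reciprocity now gives $\sum_ia_i(b_{ij}-u(h_{ij}(\sigma)))=0$ for all $j$. This contradicts (\ref{invertible}) and proves Theorem \ref{algebraic} in the present case.

\subsection{The case of a trivial composition factor}\label{second case}
We now assume Hypothesis \ref{hyp} and that the composition factors of $W$ are $1$ and $\omega$. There are then no silent primes. The curve $E$ is semistable: this is assumed if $p=3$, and for $p\geq5$ it holds because $I_\ell$ acts unipotently on $W$ for every $\ell\neq p$.

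\subsubsection{The lattice}
By Ribet's lemma \cite[Prop. 2.1]{Ribet} we may assume that $W$ is a non-split extension of $\F_p(\omega)$ by $\F_p$. There is a $G_p$-stable line $V^+\subset V$ on which $I_p$ acts by the cyclotomic character, and $V/V^+$ is unramified. Fix $\tau\in I_p$ with $\omega(\tau)\neq1$, and a basis $e_1,e_2$ of $T$ with $\tau e_1=e_1$ and $e_2\in V^+$. In this basis
\[ \rho=\begin{pmatrix}a&b\\c&d\end{pmatrix}\equiv\begin{pmatrix}1&\beta\\0&\omega\end{pmatrix}\pmod p.\]
We use the lattice $T':=\cO e_1\oplus\cO\pi e_2$, on which $\rho$ has the matrix
\begin{equation}\label{matrix}
\begin{pmatrix}a&\pi b\\ \pi^{-1}c&d\end{pmatrix}.
\end{equation}
Since $c\in\pi^2\cO$, one has $T'/\pi T'=\F_p\oplus\F_p(\omega)$. We identify $\F_p(\omega)$ with $\mu_p$. A cocycle with values in $T'/\pi T'$ is then a pair $(\alpha,\nu)$, where $\alpha\in\Hom(G_\Q,\F_p)$ and $\nu$ represents an element $r$ of $\Q^\times/(\Q^\times)^p$.

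For each prime $\ell\mid N$ other than $p$, fix $\iota_\ell\in I_\ell$ generating the maximal pro-$p$ quotient of $I_\ell$, and set $\cN_\ell:=\rho(\iota_\ell)-1$. This operator has rank one. Let $w_\ell$ generate the intersection of $T'$ with the line that it spans. By (\ref{matrix}) one has $\cN_\ell T'\subseteq\pi\cO w_\ell$. The Tate parametrization gives $\cN_\ell\rho(\Fr_\ell)=a_\ell\cN_\ell$, where $a_\ell=1$ if the reduction is split and $a_\ell=-1$ otherwise.

\subsubsection{The choice of prime}
Let $P$ consist of $p$ and the primes of split multiplicative reduction. Let $Z$ be the space of cocycles $z=(\alpha,\nu)$ such that
\begin{itemize}
\item $\nu(\tau)=0$;
\item $\alpha$ is unramified outside $P\setminus\{p\}$, and $\nu$ is unramified outside $P$;
\item for each $\ell\in P\setminus\{p\}$ one has $z(\iota_\ell)=t_\ell w_\ell$ with $t_\ell\in\F_p$.
\end{itemize}
Set $t_p:=\ord_p(r)$. The map $z\mapsto(t_\ell)_{\ell\in P}$ embeds $Z$ in $\F_p^P$. Indeed, if every $t_\ell$ vanishes then $\alpha=0$ and $\nu$ is a coboundary, which is zero because $\nu(\tau)=0$.

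For $\ell\in P\setminus\{p\}$ there is a constant $\kappa_\ell$ with $\ord_\ell(r)=\kappa_\ell t_\ell$ on $Z$. There is also a linear form $\psi_\ell$ on $\F_p^P$ with $\pi^{-1}\cN_\ell\, z(\Fr_\ell)=\psi_\ell(t)w_\ell$ on $Z$. For $y\in\F_p^P$ consider the square system
\begin{equation}\label{system}
y_\ell t_\ell=\psi_\ell(t)\quad(\ell\neq p),\qquad y_pt_p+\sum_{\ell\neq p}\kappa_\ell y_\ell t_\ell=0.
\end{equation}
The variable $y_\ell$ occurs only in the column of $t_\ell$. The determinant $\Delta(y)$ is thus a polynomial of degree at most one in each $y_\ell$, and the coefficient of $\prod_\ell y_\ell$ in it is $1$.

Set $K:=\Q(\mu_{p^mN})$. Let $y_\ell\colon G_K\to\mu_p\simeq\F_p$ be the Kummer character of $\ell$. These characters are linearly independent, as $K/\Q$ is abelian and $p$ is odd. The restriction of $\beta$ to $G_K$ is a non-zero homomorphism, as $\Q(W)/\Q$ is not abelian. We claim that
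\begin{equation}\label{choice}
\beta(\sigma)\cdot\Delta(y(\sigma))\neq0\quad\text{for some $\sigma\in G_K$.}
\end{equation}
This is clear if $\beta$ is independent of the $y_\ell$. Otherwise $\beta\cdot\Delta$ is a non-zero polynomial in the $y_\ell$ of degree at most $2<p$ in each, and so does not vanish identically on $\F_p^P$.

Let $q\nmid MNp$ be a prime such that $\Fr_q$ agrees with $\sigma$ on $K(W,\{\ell^{1/p}\}_{\ell\in P})$. Then $q\equiv1$ modulo $p^mN$. By lifting the $p$-th power residue symbol, we obtain a character $\chi$ of order $p^m$ and conductor $q$ with $\xi_\chi(\Fr_\ell)=y_\ell(\sigma)$ for all $\ell\in P$.

\subsubsection{The descent}
Suppose that $x=(x_1,x_2)$ represents a non-zero element of $H^1_f(\Q,V_\chi)$, and let $\iota$ and $\phi$ be as in Lemma \ref{tame}. After adding a coboundary, we may assume that $x_1(\iota)=0$ and $x_2(\tau)=0$. After scaling, $x$ takes values in $T'$ and its reduction $z=(\alpha,\nu)$ is a non-zero cocycle. It is unramified outside $Npq$. We examine the remaining primes.

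At $p$, the image of $H^1_f(\Q_p,V_\chi)$ in $H^1(\Q_p,(V/V^+)_\chi)$ is zero. So $x_1$ restricts to a coboundary for an unramified character, and $\alpha$ is unramified at $p$.

At $q$, the character $\alpha$ is unramified by our normalization. Its conductor therefore divides $N$, and so $\alpha(\phi)=0$. On dividing the identity of Lemma \ref{tame} by $\pi$ and using (\ref{matrix}), we find
\[ \alpha(\phi)=\beta(\sigma)\nu(\iota)\quad\text{and}\quad\nu(\phi)=0.\]
Since $\beta(\sigma)\neq0$, the cocycle $\nu$ vanishes on $G_q$. That is, $r$ is a $p$-th power in $\Q_q$.

At a prime $\ell\mid N$ other than $p$, the cocycle $x$ is a coboundary, and hence
\[ \cN_\ell\,x(\Fr_\ell)=(a_\ell\chi(\ell)-1)\,x(\iota_\ell).\]
If $a_\ell=-1$, this shows that $z$ is unramified at $\ell$. If $a_\ell=1$, then $x(\iota_\ell)\in\cO w_\ell$, and division by $\pi$ gives the equation of index $\ell$ in (\ref{system}) for $y=y(\sigma)$.

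Thus $z\in Z$. The last equation in (\ref{system}) also holds, since $r$ is a $p$-th power modulo $q$. Now (\ref{choice}) forces $z=0$. This contradiction finishes the proof of Theorem \ref{algebraic}.\qed

\section{Zeta elements over abelian $p$-extensions}\label{zeta}

In this section we assume Hypothesis \ref{hyp}. We choose $E$ in its isogeny class so that $T$ is the lattice that Kato obtains from the cohomology of $Y_1(N)$.

\subsection{Kato's elements and the main conjecture}
Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $\Q$, and set $\Lambda:=\Z_p[[\Gamma]]$. Let $F/\Q$ be a finite abelian $p$-extension unramified at $p$, with group $G$, and set $R_F:=\Lambda[G]$. Let $\Sigma$ be a finite set of primes containing those that divide $Np$ or ramify in $F$. We consider the perfect complex
\[ C_{F,\Sigma}:=R\Gamma(\Z[1/\Sigma],T\otimes R_F),\]
where $G_\Q$ acts on $R_F$ by the inverse of the tautological character. We write $H^i_{F,\Sigma}$ for its cohomology and $Q(R_F)$ for the total quotient ring. For a character $\chi$ of $G$, a subscript $\chi$ on these modules denotes base change to $\Z_p[\chi][[\Gamma]][1/p]$.

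\begin{theorem}[Kato]\label{kato}
There are elements $z_{F,\Sigma}\in H^1_{F,\Sigma}\otimes Q(R_F)$, normalized by a generator of $H^0(\mathbb{R},T)$, with the following properties.
\begin{itemize}
\item[(i)] They are compatible with corestriction, and adding a prime $q$ to $\Sigma$ multiplies $z_{F,\Sigma}$ by $1-a_qq^{-1}\Fr_q^{-1}+q^{-1}\Fr_q^{-2}$. If $e>1$ is prime to $6$ and to $\Sigma$, and $e\equiv1$ modulo $N$, then $(e-\sigma_e)^2z_{F,\Sigma}$ comes from $H^1_{F,\Sigma}$. Here $\sigma_e$ is the Artin symbol of $e$.
\item[(ii)] For each $\chi$, the module $H^2_{F,\Sigma,\chi}$ is torsion and $H^1_{F,\Sigma,\chi}$ is free of rank one. The latter contains $z_{F,\Sigma,\chi}$, which is non-zero. The characteristic ideal of $H^2_{F,\Sigma,\chi}$ divides that of $H^1_{F,\Sigma,\chi}/(z_{F,\Sigma,\chi})$.
\item[(iii)] The image of $z_{F,\Sigma,\chi}$ in $H^1(\Q_p,V_{\chi^{-1}})$ lies in $H^1_f$ if and only if $L(E,\chi,1)=0$.
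\end{itemize}
\end{theorem}

Claims (i) and (iii) are \cite[(8.1.3), Prop. 8.12, Th. 6.6 and 9.7]{Kato}; see also \cite[\S6.3]{BSS}. Claim (ii) is \cite[Th. 12.4 and 12.5]{Kato} for the twisted newform. To apply those results, note that the two zeta elements concerned agree up to Euler factors and a unit, as one sees from their dual exponentials and Rohrlich's theorem \cite{Rohrlich}. The same Euler factors account for the change in $H^2$. The local term at $p$ in \cite[Th. 12.5(3)]{Kato} vanishes on the branch we consider, because $E$ is semistable at $p$ and $\chi$ is unramified at $p$.

By (ii), the determinant $\det_{R_F}^{-1}(C_{F,\Sigma})$ identifies with a free rank one submodule
\[ D_{F,\Sigma}\subset H^1_{F,\Sigma}\otimes Q(R_F),\]
compatibly with corestriction. Suppose that a localization of $C_{F,\Sigma}$ is represented in degrees one and two by an $s\times(s+1)$ matrix. Then the localization of $D_{F,\Sigma}$ is generated by the vector of signed maximal minors of that matrix. Over a discrete valuation ring it is therefore the product of $H^1$ with the characteristic ideal of $H^2$.

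The branch of \cite[Conj. 12.10]{Kato} that contains the central point can thus be stated as follows. It does not depend on $\Sigma$ or on the choice of lattice.

\begin{conjecture}[$\mathrm{MC}(E,p)$]
The element $z_{\Q,\Sigma}$ generates $D_{\Q,\Sigma}$.
\end{conjecture}

\subsection{Statement of the main result}

\begin{theorem}\label{converse}
For all $F$ and $\Sigma$ as above, the following hold.
\begin{itemize}
\item[(i)] The element $z_{F,\Sigma}$ belongs to $D_{F,\Sigma}$.
\item[(ii)] Assume $\mathrm{MC}(E,p)$. Then $z_{F,\Sigma}$ generates $D_{F,\Sigma}$, and $L(E,\chi,1)\neq0$ for every character $\chi$ of $G$ with $H^1_f(\Q,V_\chi)=0$.
\end{itemize}
\end{theorem}

\begin{remark}
For large image, inclusions of the type in claim (i) can be proved with equivariant Kolyvagin systems, as in \cite{BSS} and \cite{Kataoka}. The passage from an equivariant inclusion to an equality by Nakayama's lemma is the method of Burns, Sakamoto and Sano \cite[\S4.3]{BSS}. Our proof of (i) uses patching in the manner of Taylor and Wiles \cite{TW}, which was applied to Euler systems by Sweeting \cite{Sweeting}. A non-equivariant divisibility without large image is proved in \cite{HR}.
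\end{remark}

\subsection{Cup products with tame characters}
Set $\Omega:=\Lambda/p\Lambda$, write $\Bbbk$ for its fraction field, and set $\WW:=W\otimes\Omega$. Let $\WW'$ be the same module with the action on $\Omega$ inverted, so that there is a perfect pairing $\WW\times\WW'\to\Omega\otimes\mu_p$. Set
\[ s:=\dim_\Bbbk H^2(\Z[1/\Sigma],\WW)\otimes\Bbbk.\]
By the Euler characteristic formula, $H^1(\Z[1/\Sigma],\WW)$ has rank $s+1$.

Adding a silent prime $q$ to $\Sigma$ does not change these cohomology groups. So cup product with a character $\xi\colon G_\Q\to\F_p$ of conductor $q$ defines an element $a_\xi$ of the compact module
\[ \cH:=\Hom_\Omega\bigl(H^1(\Z[1/\Sigma],\WW),H^2(\Z[1/\Sigma],\WW)\bigr).\]
We call an element of $\cH$ `attainable' if it is the limit of a sequence $a_{\xi_n}$, where the conductor of $\xi_n$ is a silent prime congruent to $1$ modulo $p^n$.

\begin{proposition}\label{span}
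If $W$ is irreducible, then the attainable elements span $\cH\otimes\Bbbk$.
\end{proposition}

\begin{proof}
No prime splits completely in the cyclotomic tower, so $H^0(\Q_v,\WW')=0$ for all $v$. By Poitou--Tate duality \cite[Ch. 5]{Nekovar}, the space $H^2(\Z[1/\Sigma],\WW)\otimes\Bbbk$ is therefore dual to the span of the classes in $H^1(\Z[1/\Sigma],\WW')$ that are locally trivial at $\Sigma$. Choose cocycles $c'_1,\dots,c'_s$ representing such classes that give a basis of this span. Choose cocycles $c_0,\dots,c_s$ with values in $\WW$ that give a basis of $H^1(\Z[1/\Sigma],\WW)\otimes\Bbbk$.

The group $H^2(\Z[1/\Sigma],\Omega\otimes\mu_p)$ injects into the sum of its localizations. So $c_i\cup c'_j=\partial h_{ij}$ for cochains $h_{ij}$ unramified outside $\Sigma$. Let $\xi$ have silent prime conductor $q\notin\Sigma$, and write $c'_j=\partial w_{j,v}$ on $G_v$ for $v\in\Sigma\cup\{q\}$. Since $\xi\cup c_i\cup c'_j=-\partial(\xi\cup h_{ij})$, the pairing of $a_\xi(c_i)$ with $c'_j$ is, up to a universal sign,
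\[ \sum_{v\in\Sigma\cup\{q\}}\inv_v\bigl(\xi\cup(h_{ij}+c_i\cup w_{j,v})\bigr).\]
If every prime in $\Sigma$ is a $p$-th power modulo $q$, then only the term $v=q$ survives. For a suitable normalization of $\xi$ and a fixed identification $\mu_p\simeq\F_p$, this term is $H_{ij}(\Fr_q)$, where
\[ H_{ij}(\sigma):=h_{ij}(\sigma)+\bigl\langle c_i(\sigma),\sigma(\sigma-1)^{-1}c'_j(\sigma)\bigr\rangle.\]
This is a continuous function of the silent element $\sigma$.

Set $K:=\Q(W,\mu_{p^\infty})$, let $\gamma$ be a commutator of $G_K$, and let $\sigma_0$ be as in Lemma \ref{image}(i). Then $\gamma\sigma_0$ is silent and fixes all $p$-power roots of rational numbers. By approximating it with Frobenius elements, we see that $(H_{ij}(\gamma\sigma_0))_{i,j}$ is the matrix of an attainable element. Subtracting the matrix for $\gamma=1$ and using Lemma \ref{commutator}, we find that the span of the attainable elements contains
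\begin{equation}\label{forms}
\bigl(\langle c_i(g'),c'_j(g)\rangle-\langle c_i(g),c'_j(g')\rangle\bigr)_{i,j}\qquad(g,g'\in G_K).
\end{equation}

Set $U:=\WW\otimes\Bbbk$ and $U':=\WW'\otimes\Bbbk$. These representations are absolutely irreducible, and they are not isomorphic because their determinants differ. A non-trivial element of $\Gal(K/\Q(W))$ is central in $\Gal(K/\Q)$ and acts on each of them by a scalar other than $1$. Restriction to $G_K$ is therefore injective on their first cohomology groups.

The $\Bbbk$-span of the vectors $((c_i(g))_i,(c'_j(g))_j)$, for $g\in G_K$, is a subrepresentation of $U^{s+1}\oplus(U')^s$. If it were proper, a non-trivial linear combination of the $c_i$, or of the $c'_j$, would vanish on $G_K$. So it is the whole space. Since (\ref{forms}) is bilinear in the vectors attached to $g$ and $g'$, the span of the matrices (\ref{forms}) contains every elementary matrix.
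\end{proof}

\subsection{The proof of Theorem \ref{converse}}
We omit the subscripts $F$ and $\Sigma$.

\subsubsection{Claim (i)}
The ring $R$ is Cohen--Macaulay, so it is enough to prove the claim at each prime of height one. At primes that do not contain $p$ it follows from Theorem \ref{kato}(ii). The only other prime is $\fp:=\ker(R\to\Omega)$.

Fix $e$ as in Theorem \ref{kato}(i) and set $y:=(e-\sigma_e)^2z$. The element $\sigma_e$ has infinite order in $\Gamma$, so $e-\sigma_e\notin\fp$. We must therefore show that $y\in D_\fp$.

If $s=0$, then $C_\fp$ is a free module of rank one in degree one. Hence $D_\fp=H^1_\fp$ and there is nothing to prove. This covers reducible $W$. In that case the composition factors become trivial over an abelian field, and the theorem of Ferrero and Washington \cite{FW} shows that $H^2(\Z[1/\Sigma],\WW)$ is finite (compare \cite[\S3]{CS}).

Assume then that $W$ is irreducible and $s\geq1$. As $H^0(\Q,W)=0$, the complex $C$ has a minimal representative $A\colon R^{r+1}\to R^r$ in degrees one and two, and $y\in\ker A$. By Proposition \ref{span} there is a basis $a_1,\dots,a_k$ of $\cH\otimes\Bbbk$ consisting of attainable elements, where $k=s(s+1)$.

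For each $n$ choose characters $\xi_{n,1},\dots,\xi_{n,k}$ whose conductors $q_{n,i}$ are distinct silent primes congruent to $1$ modulo $p^n$, in such a way that $a_{\xi_{n,i}}\to a_i$. We take these primes outside $\Sigma$ and prime to $e$. Let $F_n$ be the compositum of $F$ and the cyclic fields of degree $p^n$ and conductor $q_{n,i}$, and set $\Sigma_n:=\Sigma\cup\{q_{n,i}\}_i$. Choosing generators dual to the $\xi_{n,i}$, we can write
\[ R_{F_n}=R[[X_1,\dots,X_k]]/J_n,\qquad J_n:=\bigl((1+X_i)^{p^n}-1\bigr)_{i}.\]

The new primes are silent, so the base change of $C_{F_n,\Sigma_n}$ to $R$ is isomorphic to $C$. The complex $C_{F_n,\Sigma_n}$ is therefore represented by a matrix $A_n$ over $R_{F_n}$ that lifts $A$. For the same reason, the Euler factors at the new primes are units. So a unit multiple $y_n$ of $(e-\sigma_e)^2z_{F_n,\Sigma_n}$ lies in $\ker A_n$ and lifts $y$.

Lift the entries of $A_n$ and $y_n$ to the compact ring $R[[X]]:=R[[X_1,\dots,X_k]]$, and pass to a convergent subsequence. The ideals $J_n$ decrease to zero, so the limits satisfy
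\[ A_\infty y_\infty=0,\qquad A_\infty(0)=A,\qquad y_\infty(0)=y.\]
The coefficient of $X_i$ in $A_n$ induces a map $\ker(A\otimes\Omega)\to\mathrm{coker}(A\otimes\Omega)$. This is the connecting homomorphism of the first order deformation of $\WW$ in the direction $X_i$, and so it is $a_{\xi_{n,i}}$ up to a universal sign. Hence the coefficient of $X_i$ in $A_\infty$ induces $\pm a_i$.

Let $\mathcal{R}$ be the localization of $R[[X]]$ at the prime $(\fp,X_1,\dots,X_k)$. It is flat over $R_\fp$, and $\mathcal{R}/\fp\mathcal{R}$ is a regular local ring with residue field $\Bbbk$ and parameters $X_i$. Over $\mathcal{R}$ we can split off the invertible part of $A_\infty$. This leaves an $s\times(s+1)$ matrix $A'$ whose reduction modulo $\fp$ has no constant term and has linear term $\pm\sum_ia_iX_i$.

By the choice of the $a_i$, this linear term is a generic matrix. Its maximal minors have no common factor, and so neither do those of $A'$ modulo $\fp$. The ideal of maximal minors of $A'$ thus contains two elements that form a regular sequence modulo $\fp$. By flatness they form a regular sequence in $\mathcal{R}$. The criterion of Buchsbaum and Eisenbud \cite[Th. 20.9]{Eisenbud} now shows that $\ker A'$ is generated by the vector of signed maximal minors of $A'$.

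In particular, $y_\infty$ is an $\mathcal{R}$-multiple of that vector. On setting $X_1=\dots=X_k=0$ we obtain $y\in D_\fp$, which proves claim (i).

\subsubsection{Claim (ii)}
By claim (i), $z=\lambda b$ for a basis $b$ of $D$ and some $\lambda\in R$. The conjecture $\mathrm{MC}(E,p)$ says that the image of $\lambda$ in $\Lambda$ is a unit. Since $G$ is a $p$-group, $R$ is local, and so $\lambda$ is a unit.

Suppose that $H^1_f(\Q,V_\chi)=0$. Then $H^1_f(\Q,V_{\chi^{-1}})=0$ too, as $\chi$ and $\chi^{-1}$ are conjugate over $\Q_p$. Global duality and the vanishing of the local groups $H^2$ give $H^2(\Z[1/\Sigma],V_{\chi^{-1}})=0$. So $H^2_\chi$ vanishes at the augmentation ideal of $\Z_p[\chi][[\Gamma]][1/p]$, and $z_\chi$ generates $H^1_\chi$ there. Its image in $H^1(\Z[1/\Sigma],V_{\chi^{-1}})$ is therefore non-zero.

This image is not in the Selmer group, and it satisfies the local conditions away from $p$ automatically. It must therefore fail the condition at $p$, and Theorem \ref{kato}(iii) gives $L(E,\chi,1)\neq0$.\qed

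\section{Non-vanishing of twisted $L$-values}\label{nonvanishing}

\subsection{Statement of the main results}

\begin{theorem}\label{conditional}
Assume Hypothesis \ref{hyp} and $\mathrm{MC}(E,p)$.
\begin{itemize}
\item[(i)] For each $m\geq1$ there are an integer $n_0$ and a set of primes $q$ of positive density for which $L(E,\chi,1)\neq0$ for some character $\chi$ of order $p^m$ and conductor $n_0q$.
\item[(ii)] For each positive multiple $d$ of $p$ there are infinitely many primitive Dirichlet characters $\chi$ of order $d$ with $L(E,\chi,1)\neq0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{main}
Let $E$ be an elliptic curve over $\Q$ and $p$ an odd prime of good reduction. Suppose that either
\begin{itemize}
\item[(a)] $E$ is semistable, or
\item[(b)] $p\geq5$ and $E$ is ordinary at $p$.
\end{itemize}
Then for every positive multiple $d$ of $p$ there are infinitely many primitive Dirichlet characters $\chi$ of order $d$ with $L(E,\chi,1)\neq0$.

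In case (a) there is in addition, for each $m\geq1$, a set of primes $q\equiv1\pmod{p^m}$ of positive density such that $L(E,\chi,1)\neq0$ for every character $\chi$ of order $p^m$ and conductor $q$.
\end{theorem}

\begin{remark}
We compare Theorem \ref{main} with earlier work.

\noindent(i) For odd $d$ and $L(E,1)=0$, the closest results are \cite[Th. 1.4 and Cor. 1.5]{KN}; see also \cite{FN}. They apply to a set of primes $p$ of density one. They require that $E(\Q)[p]=0$ and that some Kurihara number is a $p$-adic unit, which is not expected when $p$ divides a Tamagawa number. Where they apply, they produce more characters than we do, by a power of a logarithm.

\noindent(ii) For $p=3$, the theorem shows that every semistable curve of conductor prime to $3$ has non-vanishing cubic twists for a positive density of prime conductors. The curve may have any rank, and may have a rational point of order three.
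\end{remark}

\begin{remark}\label{limits}
Theorem \ref{main} says nothing when $d$ has no prime factor of the kind required. For odd $d$ and semistable $E$, the remaining case is that all prime factors of $d$ divide $N$. Theorem \ref{conditional} reduces that case to the main conjecture at any one of them. For general $E$ it does the same at multiplicative and supersingular primes $p\geq5$. We have not treated primes of additive reduction.
\end{remark}

\subsection{The proof of Theorem \ref{conditional}}
Claim (i) follows from Theorems \ref{algebraic} and \ref{converse}(ii).

For claim (ii), let $p^m$ be the exact power of $p$ dividing $d$ and take $M=d$ in Theorem \ref{algebraic}. This gives infinitely many non-vanishing twists of order $p^m$, with odd conductor prime to $Nd$. We then apply the next lemma once for each of the other prime factors of $d$. It is a version of the propagation argument of Kriz and Nordentoft \cite{KN}.

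\begin{lemma}
Let $\ell$ be a prime dividing $d$, and let $k\geq1$. Let $\psi\neq1$ be an even character of order prime to $\ell$ and of odd conductor $f$ prime to $Nd$, with $L(E,\psi,1)\neq0$. Then there is an even character $\chi$ of order $\ell^k$ and of odd conductor prime to $Ndf$ with $L(E,\psi\chi,1)\neq0$.
\end{lemma}

\begin{proof}
The field $\Q(E[\ell],\mu_{2\ell^k})$ is unramified at $f$. So there are infinitely many primes $q\nmid2Ndf$ that split completely in it and satisfy $\psi(q)\neq1$. For these primes the number
\[ a_q-\psi(q)-\psi(q)^{-1}\equiv(1-\psi(q))(1-\psi(q)^{-1})\pmod{\ell}\]
is a unit at $\ell$. Take $n$ of them, let $Q$ be their product, and let $H\simeq(\Z/\ell^k)^n$ be the corresponding quotient of $(\Z/Q)^\times$. Write $[\,\cdot\,]^+$ for the even modular symbol of $E$, scaled to take integer values, and set
\[ \theta:=\sum_{a\in(\Z/fQ)^\times}\Bigl[\frac{a}{fQ}\Bigr]^+\psi(a)\,\sigma_a\in\Z[\psi][H].\]
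By the norm relations and interpolation formula of \cite[\S1]{MT}, the value $\chi(\theta)$ is a multiple of $\overline{L(E,\psi\chi,1)}$ for every character $\chi$ of $H$. Moreover, the augmentation of $\theta$ is the product of the above units with a non-zero number that does not depend on $Q$.

Suppose that $\chi(\theta)=0$ for all $\chi$ of order exactly $\ell^k$. Then $\theta$ is fixed by the subgroup $\ell^{k-1}H$, which has order $\ell^n$, and so its augmentation is divisible by $\ell^n$. This is false for large $n$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
Hypothesis \ref{hyp} holds in both cases, so we must check $\mathrm{MC}(E,p)$. At a good ordinary prime this is equivalent to Mazur's main conjecture, by \cite[\S17.13]{Kato}. We use the following results, three of which (\cite{KY}, \cite{CLW} and \cite{HR}) we cite in preprint form.

\begin{itemize}
\item Mazur's conjecture holds when $p$ is an odd prime of good reduction and $W$ is reducible. This is due to Greenberg and Vatsal \cite{GV}, Castella, Grossi and Skinner \cite{CGS}, and Keller and Yin \cite{KY}. The combined statement is \cite[Th. 3.2.1]{LY}.
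\item Mazur's conjecture holds when $p\geq3$ is good ordinary and $W$ is irreducible and ramified at some prime of multiplicative reduction. This is due to Kato \cite{Kato} and Skinner and Urban \cite{SU}; see \cite[Th. A]{Skinner}. For semistable $E$ such a prime exists, by level lowering \cite{Ribet2}.
\item Kato's conjecture holds, on the branch of the central point, when $E$ is semistable and $p>2$ is supersingular. This is the weight two case of the main theorem of Castella, Liu and Wan \cite{CLW}.
\item Kato's conjecture holds when $p\geq5$ is good ordinary and $W$ is absolutely irreducible over $\Q(\mu_p)$, by \cite[Th. C]{HR}. For large image this is due to Burungale, Castella and Skinner \cite{BCS}.
\end{itemize}

The first three results cover case (a). The first and last cover case (b). Indeed, suppose that $W$ is irreducible but not absolutely irreducible over $\Q(\mu_p)$. Then $W\simeq W\otimes\omega^{(p-1)/2}$. Since $I_p$ acts through the characters $1$ and $\omega$, this forces $p=3$. The first assertion of the theorem now follows from Theorem \ref{conditional}(ii).

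Finally, if $E$ is semistable and $W$ is reducible, then one composition factor is unramified everywhere and so is trivial. In case (a) we may therefore take $n_0=1$ in Theorem \ref{algebraic}. The characters of order $p^m$ and prime conductor $q$ are Galois conjugate, so by the rationality of modular symbols their $L$-values vanish or not together. This gives the second assertion.\qed

\begin{thebibliography}{99}

\bibitem{BSS} D. Burns, R. Sakamoto and T. Sano, \emph{On the theory of higher rank Euler, Kolyvagin and Stark systems, III: applications}, preprint, 2019.

\bibitem{BCS} A. Burungale, F. Castella and C. Skinner, \emph{Base change and Iwasawa main conjectures for $\mathrm{GL}_2$}, Int. Math. Res. Not. (2025).

\bibitem{CGS} F. Castella, G. Grossi and C. Skinner, \emph{Mazur's main conjecture at Eisenstein primes}, Math. Ann. (2025).

\bibitem{CLW} F. Castella, Z. Liu and X. Wan, \emph{Kato's main conjecture for nonordinary modular forms}, arXiv:2608.29470.

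\bibitem{CS} J. Coates and R. Sujatha, \emph{Fine Selmer groups of elliptic curves over $p$-adic Lie extensions}, Math. Ann. \textbf{331} (2005), 809--839.

\bibitem{DFK} C. David, J. Fearnley and H. Kisilevsky, \emph{Vanishing of $L$-functions of elliptic curves over number fields}, in: Ranks of elliptic curves and random matrix theory, London Math. Soc. Lecture Note Ser. \textbf{341}, 2007, 247--259.

\bibitem{Eisenbud} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Grad. Texts in Math. \textbf{150}, Springer, 1995.

\bibitem{FKK} J. Fearnley, H. Kisilevsky and M. Kuwata, \emph{Vanishing and non-vanishing Dirichlet twists of $L$-functions of elliptic curves}, J. London Math. Soc. \textbf{86} (2012), 539--557.

\bibitem{FW} B. Ferrero and L. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979), 377--395.

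\bibitem{FN} M. Fischer and A. C. Nordentoft, \emph{Diophantine rank stability and non-vanishing of $L$-functions}, arXiv:2606.31646.

\bibitem{GV} R. Greenberg and V. Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. \textbf{142} (2000), 17--63.

\bibitem{HR} \emph{Higher-rank Euler system arguments without big-image hypotheses}, preprint, arXiv:2612.43967.

\bibitem{Kataoka} T. Kataoka, \emph{Equivariant Iwasawa theory for elliptic curves}, Math. Z. \textbf{298} (2021), 1653--1725.

\bibitem{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem{KY} T. Keller and M. Yin, \emph{On the anticyclotomic Iwasawa theory of newforms at Eisenstein primes of semistable reduction}, arXiv:2402.12781.

\bibitem{KN} D. Kriz and A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

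\bibitem{LY} Z. Lin and M. Yin, \emph{On Greenberg's conjecture for rational elliptic curves at Eisenstein primes}, arXiv:2609.40282.

\bibitem{MR} B. Mazur and K. Rubin, \emph{Diophantine stability}, with an appendix by M. Larsen, Amer. J. Math. \textbf{140} (2018), 571--616.

\bibitem{MT} B. Mazur and J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. \textbf{54} (1987), 711--750.

\bibitem{Nekovar} J. Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem{Ribet} K. Ribet, \emph{A modular construction of unramified $p$-extensions of $\Q(\mu_p)$}, Invent. Math. \textbf{34} (1976), 151--162.

\bibitem{Ribet2} K. Ribet, \emph{On modular representations of $\Gal(\overline\Q/\Q)$ arising from modular forms}, Invent. Math. \textbf{100} (1990), 431--476.

\bibitem{Rohrlich} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.

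\bibitem{Skinner} C. Skinner, \emph{Multiplicative reduction and the cyclotomic main conjecture for $\mathrm{GL}_2$}, Pacific J. Math. \textbf{283} (2016), 171--200.

\bibitem{SU} C. Skinner and E. Urban, \emph{The Iwasawa main conjectures for $\mathrm{GL}_2$}, Invent. Math. \textbf{195} (2014), 1--277.

\bibitem{Smith} A. Smith, \emph{Governing fields and statistics for $4$-Selmer groups and $8$-class groups}, preprint, 2016.

\bibitem{Sweeting} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, preprint, 2020.

\bibitem{TW} R. Taylor and A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. \textbf{141} (1995), 553--572.

\end{thebibliography}

\end{document}
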